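\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\renewcommand\P{{\mathbb P}}
\newcommand\bM{\overline M}
\newcommand\bT{\overline T}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Lipschitz geometry of complex algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify complex algebraic surfaces in $\C^N$, with arbitrary singularities, up to bilipschitz homeomorphism at infinity, for both the outer and the inner metric. The complete invariant is a finite diagram of $3$-manifolds, coverings and rational exponents. For smooth simply connected surfaces, with two kinds of curve at infinity excluded, we deduce a global classification after taking the product with $\C$.
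\end{abstract}

\maketitle

\section{Introduction}

A subset of $\C^N$ has an outer metric, given by Euclidean distance, and an inner metric, given by lengths of paths. For complex curves the corresponding bilipschitz classifications are well understood. This paper treats the next dimension. A \textbf{surface} is a reduced algebraic subset of $\C^N$ of pure complex dimension two. It may be reducible and may have non-isolated singularities.

\begin{definition}
Two surfaces $X$ and $X'$ have the same \textbf{outer Lipschitz geometry at infinity} if there are compact sets $K,K'$ and a homeomorphism $X\setminus K\to X'\setminus K'$ which is bilipschitz for the Euclidean distance. They have the same \textbf{inner Lipschitz geometry at infinity} if there is a homeomorphism $X\setminus K\to X'\setminus K'$ which matches bounded sets and changes lengths of paths by a bounded factor. These maps are not assumed to be semialgebraic.
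\end{definition}

Germs of complex curves were classified by Pham and Teissier \cite{PT}, Fernandes \cite{F}, and Neumann and Pichon \cite{NP}. Targino \cite{T} classified algebraic plane curves, at infinity and globally. Fernandes and Sampaio \cite{FS} gave the global inner classification of real semialgebraic surfaces with isolated singularities.

For germs of complex surfaces, the inner classification is due to Birbrair, Neumann and Pichon \cite{BNP}, and Cherik \cite{Ch} extended it to non-isolated singularities. Many outer invariants of such germs are known \cite{NP2,NPP}, but to our knowledge no complete one has been published. At infinity, Fern\'andez de Bobadilla, Fernandes and Sampaio \cite{BFS} proved that the degree of a surface is an outer invariant.

We attach to a surface an \textbf{outer diagram}. It cuts the link at infinity along tori into layers indexed by rational rates $1=q_0>q_1>\dots>q_m$. Each layer is a finite covering of a $3$-manifold, and each pair of sheets carries an exponent which measures their distance. The layers of rate less than $1$ fibre over circles. The set $Q$ of rates has to contain finitely many numbers which depend on the surface, and is then called \textbf{admissible}.

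\begin{theorem}\label{outer}
Let $X$ and $X'$ be surfaces, and let $Q$ be admissible for both. The following are equivalent:
\begin{enumerate}
\item $X$ and $X'$ have the same outer Lipschitz geometry at infinity;
\item their outer diagrams with rates $Q$ are isomorphic.
\end{enumerate}
\end{theorem}

Forgetting the coverings and absorbing certain solid tori gives the \textbf{inner diagram}.

\begin{theorem}\label{inner}
Under the same hypotheses, the following are equivalent:
\begin{enumerate}
\item $X$ and $X'$ have the same inner Lipschitz geometry at infinity;
\item their inner diagrams with rates $Q$ are isomorphic.
\end{enumerate}
\end{theorem}

Removing an open collar of infinity from a smooth surface leaves a compact $4$-manifold, its \textbf{core}. An isomorphism of outer diagrams gives a homeomorphism between the boundaries of the cores.

\begin{theorem}\label{global}
Let $X$ and $X'$ be smooth connected surfaces, with their outer metrics. Consider the conditions:
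\begin{enumerate}
\item some isomorphism of outer diagrams extends to a bilipschitz homeomorphism of the cores;
\item $X$ and $X'$ are bilipschitz homeomorphic;
\item $X\times\C$ and $X'\times\C$ are bilipschitz homeomorphic;
\item some isomorphism of outer diagrams extends to a homeomorphism of the cores.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$ and $(4)\Rightarrow(3)$. If $X$ is simply connected and its curve at infinity is neither a union of concurrent lines nor a smooth rational curve, then $(3)\Leftrightarrow(4)$.
\end{theorem}

We do not obtain a complete global invariant without the factor $\C$. The cores have real dimension four, where the Lipschitz and topological categories differ \cite{DS}.

Our metric blocks are adapted from \cite{BNP}, and exponents measuring the distance between sheets appear in \cite{NP2,NPP}. The tree of balls that we use is related to the carousel tree of \cite{NP,T} and to Halupczok's non-archimedean stratifications \cite{Hal}. At infinity the separating tori can be compressible, so the topology of the link does not locate them (Example \ref{ex}). We recover them from one metric quantity, the scale below which the surface is a product of a ball and a finite set.

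Section \ref{diagrams} constructs the diagrams. Section \ref{invariance} proves $(1)\Rightarrow(2)$ of Theorems \ref{outer} and \ref{inner}, and Section \ref{converse} proves the converses. Theorem \ref{global} is proved in the last section.

\section{Surfaces, their trees of balls and their diagrams}\label{diagrams}

We write $f\lesssim g$ if $f\le cg$ for a constant $c$, and $f\approx g$ if $f\lesssim g\lesssim f$. Along a sequence going to infinity, $f\ll g$ means $f/g\to0$. Manifolds may be disconnected or empty.

\begin{definition}
Fix rational numbers $1=q_0>\dots>q_m$ and put $q_{m+1}=-\infty$. A \textbf{diagram} with these rates consists of the following smooth data.
\begin{itemize}
\item Finite coverings $M_i\to\bM_i$ of compact $3$-manifolds, for $0\le i\le m$, and finite coverings $T_i\to\bT_i$ of unions of tori, for $1\le i\le m+1$. We are given identifications $\partial M_i=T_i\sqcup T_{i+1}$, where $T_0=\emptyset$. The map $\partial M_i\to\bT_i\sqcup\bT_{i+1}$ factors through $\partial\bM_i$.
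\item For $i\ge1$, closed $1$-manifolds $S_i$, local diffeomorphisms $S_{i+1}\to S_i$, and surjective fibrations $\bT_i\to S_i$ and $\bM_i\to S_i$. These are compatible on $\partial M_i$.
\item An \textbf{exponent} for each pair of distinct points in a fibre of one of the coverings, locally constant in the pair. For $M_i\to\bM_i$ it is a rational number $\beta<q_i$. For $T_i\to\bT_i$ it is a rational affine function $a+bq$, with $a+bq<q$ for $q_i<q<q_{i-1}$.
\end{itemize}
An \textbf{isomorphism} is a system of diffeomorphisms which commutes with all these maps and preserves the exponents.
\end{definition}

The \textbf{model} of a diagram is glued from the blocks
\begin{align*}
V_i&=M_i\times\{r\ge R\},&& dr^2+r^2d\theta^2+r^{2q_i}g,\\
A_i&=T_i\times\{r\ge R,\ r^{q_i}\le s\le r^{q_{i-1}}\},&& dr^2+r^2d\theta^2+ds^2+s^2g.
\end{align*}
Here $g$ is any Riemannian metric on the compact factor. The form $d\theta$ is pulled back from $S_1$ and is omitted on $V_0$. We glue $A_i$ to $V_i$ and $V_{i-1}$ along $T_i\times\{r\ge R\}$. In $A_{m+1}$ we collapse $\{s=0\}$ by the map $T_{m+1}\to S_{m+1}$. The \textbf{scale function} $\rho$ equals $r^{q_i}$ on $V_i$ and $s$ on $A_i$.

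A point of $A_i\cup V_i\cup A_{i+1}\cup\cdots$ is said to have \textbf{depth} $\ge i$. Such a point has an image in $S_i$. We let $S_0$ be a point. There are two kinds of jump between points with the same value of $r$.
\begin{itemize}
\item A \textbf{sheet jump} joins two points of $V_i$ over the same point of $\bM_i$, at cost $r^\beta$. It also joins two points of $A_i$ with the same $s$ over the same point of $\bT_i$, at cost $r^as^b$.
\item A \textbf{ball jump} joins two points $x,y$ of depth $\ge i$ with the same image in $S_i$, at cost $\max\{r^{q_i},\rho(x),\rho(y)\}$.
\end{itemize}

\subsection*{The tree of balls}
Let $X\subset\C^N$ be a surface. We may assume $N\ge3$. Let $C\subset\P^{N-1}$ be its curve at infinity, and let $Z$ be the cone over $C$. Choose a linear form $\ell$ which vanishes on no component of $C$, and put $X_t=X\cap\{\ell=t\}$.

Let $\mathbb K$ be the field of convergent Puiseux series in $1/t$. For a vector over $\mathbb K$, $\deg$ denotes the largest exponent of $t$ which occurs in it. Consider the curve $Y=\{x\in X(\mathbb K):\ell(x)=t\}$ and the balls
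$$B(\gamma,q)=\{x\in\mathbb K^N:\ell(x)=t,\ \deg(x-\gamma)\le q\},\qquad \ell(\gamma)=t,$$
of \textbf{rate} $q$. The \textbf{reduction} $\Gamma(B)\subset\ker\ell$ is the set of coefficients of $t^q$ in $x-\gamma$, for $x\in Y\cap B$. It is the limit of the curves $(X_t-\gamma(t))/t^q$, so it is an affine curve or is empty. We write $B_p$ for the open ball of points of $B$ whose coefficient is $p$.

We use three standard facts.
\begin{itemize}
\item[(F1)] Fix $\gamma$. Outside finitely many values of $q$, the reduction of $B(\gamma,q)$ is a union of lines through $0$ and is locally constant in $q$. Just above any given $q$ it is the tangent cone at infinity of $\Gamma(B(\gamma,q))$, and just below it is the tangent cone at $0$. This follows by splitting the Chow form of $Y-\gamma$ into weight components for dilations and reading its Newton polygon.
\item[(F2)] Work over the completion of $\mathbb K$. A linear form which is finite on $\Gamma(B)$ maps $Y\cap B$ finitely to a disc. An analytic function without zeros on a disc has constant degree. A finite \'etale covering of a disc is trivial, since the residue characteristic is zero. See \cite{BGR} and \cite[\S6.3]{Ber}.
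\item[(F3)] In an algebraically closed valued field, definable subsets of powers of the value group are piecewise linear. A definable map from a variety over the residue field to the value group has finite image. See \cite{HHM}.
\end{itemize}

\begin{definition}
A ball $B$ is \textbf{flat} if $\Gamma(B)$ is a possibly empty union of parallel lines and the following holds for a linear form $u$ which is not constant on them: $Y\cap B$ is a disjoint union of analytic graphs over the disc $u(B)$, and the difference of any two graphs has constant degree.
\end{definition}

The choice of $u$ does not matter, and a ball inside a flat ball is flat. By (F2), the condition on graphs says that $u$ is \'etale on $Y\cap B$ and that $\deg(x-y)$ takes finitely many values on pairs with $u(x)=u(y)$. Hence flatness is definable.

The \textbf{tree} $\mathcal T$ consists of the root $\{\deg x\le1\}$ and of the balls $B(\gamma,q)$, with $-\infty\le q<1$, such that no $B(\gamma,q')$ with $q'>q$ is flat. Its elements of rate $-\infty$ are the singular points of $Y$. For $B\in\mathcal T$, a point $p\in\Gamma(B)$ is \textbf{special} if $B_p$ contains an element of $\mathcal T$, and \textbf{ordinary} otherwise.

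\begin{lemma}\label{tree}
There is a finite set $Q=\{1=q_0>\dots>q_m\}\subset\Q$ with the following properties. An edge means a segment of $\mathcal T$ with rates in some interval $(q_i,q_{i-1})$.
\begin{enumerate}
\item[(a)] $\mathcal T$ has finitely many minimal elements. Their rates, and those of the branch points of $\mathcal T$, lie in $Q\cup\{-\infty\}$.
\item[(b)] Along an edge, the reduction is a fixed union of lines through its only special point.
\item[(c)] Let $B\in\mathcal T$ have finite rate $q$, and let $p$ be ordinary. Then $\Gamma(B)$ is smooth at $p$, and $Y\cap B_p$ consists of disjoint graphs whose tangent lines reduce to $T_p\Gamma(B)$. Their differences have constant degrees less than $q$. As $p$ varies, these degrees form a finite set. Along an edge this set is given by finitely many affine functions of $q$ with disjoint graphs.
\item[(d)] Let $B$ be minimal in $\mathcal T$, of finite rate less than $1$. If $\Gamma(B)$ is a union of parallel lines, then one of the affine functions on the edge above $B$ is not constant.
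\end{enumerate}
\end{lemma}

Such a set $Q$ is \textbf{admissible}. It remains admissible when more rates are added.

\begin{proof}
Choose a finite spanning set $U$ of linear forms on $\ker\ell$ such that, for any $\deg X$ lines through $0$, some $u\in U$ vanishes on none of them. Enough forms in general position will do. Let $W$ be the finite set consisting of the singular points of $Y$, the isolated zeros of $du$ for $u\in U$, and the points occurring in isolated solutions of
$$u(x)=u(y),\quad u'(x)=u'(y),\quad x\ne y\in Y\qquad(u,u'\in U).$$

Suppose that $B$ misses $W$ and that $\Gamma(B)$ is a union of lines through $0$. Take $u\in U$ vanishing on none of them. By (F2), $Y\cap B$ is a disjoint union of graphs $g_j$. Each $u'(g_j-g_k)$ is identically zero or has no zero, so $g_j-g_k$ has constant degree. This is impossible if $g_j$ and $g_k$ reduce to different lines through $0$. Hence $B$ is flat.

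By (F1), every ball of $\mathcal T$ of rate less than $1$ therefore meets $W$. For $\gamma\in W$, the set of $q$ for which $B(\gamma,q)$ is not flat is a definable interval. This gives (a), and (F1) gives (b).

Let $p$ be ordinary. All closed balls in $B_p$ are flat, so by (F1) the tangent cone of $\Gamma(B)$ at $p$ is one line. Exhausting $B_p$ by closed balls gives the description of $Y\cap B_p$ as a union of graphs over a coordinate $u$.

In a fixed complex neighbourhood of $p$, the rescaled curves $X_t$ have no ramification for $u$ when $t$ is large. So these graphs are holomorphic in $u$ and in $\tau=t^{-1/e}$ near $\tau=0$, for some integer $e$. A difference of constant degree less than $q$ is, after rescaling, divisible by $\tau$. Thus all the graphs have the same limit, and $\Gamma(B)$ is smooth at $p$. The rest of (c) follows from (F3), after enlarging $Q$.

In (d), every point of $\Gamma(B)$ is ordinary. So a form $u$ which is not constant on the lines is \'etale on $Y\cap B$. It remains \'etale on a slightly larger ball $B'$, whose reduction is a line. If all the affine functions were constant, the degrees of differences on $B'$ would form a finite set. Then $B'$ would be flat, contrary to $B\in\mathcal T$.
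\end{proof}

\subsection*{The outer diagram}

\begin{proposition}\label{blocks}
If $Q$ is admissible, a neighbourhood of infinity in $X$ is homeomorphic to the model of a diagram with rates $Q$. Under this homeomorphism $r\approx|x|$, and lengths change by a bounded factor. The Euclidean distance $d$ has the following properties.
\begin{enumerate}
\item[(P1)] There is $c>0$ such that, if $\rho(x)>0$ and $r(x)$ is large, the ball of radius $c\rho(x)$ about $x$ lies in an open set uniformly bilipschitz to $D\times F_x$. Here $D$ is a Euclidean $4$-ball. The finite set $F_x$ consists of $x$ and the points joined to it by sheet jumps, and its distances are comparable to the costs. The \textbf{sheet} $D\times\{y\}$ passes through $y$.
\item[(P2)] For $i\ge1$, the distance between the ends of a ball jump is $\lesssim$ its cost. Conversely, if $x,y$ have depth $\ge i$ and $\rho(x),\rho(y),d(x,y)\ll r^{q_{i-1}}$, then the distance between their images in $S_i$ tends to $0$.
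\end{enumerate}
\end{proposition}

We call this diagram the \textbf{outer diagram} of $X$. Theorem \ref{outer}, applied to the identity map, will show that its isomorphism class depends only on $X$ and $Q$.

\begin{proof}
Suppose that a semialgebraic estimate about one or two points of $X_t$ fails along a sequence with $t\to\infty$. By curve selection it fails along a real Puiseux arc. Inverting the series $t=\ell(x(\tau))$ turns this arc into one or two points of $Y$. In this way the statements of Lemma \ref{tree} give uniform estimates. Curve selection also shows that the angle between $x$ and $T_xX$ tends to $0$ at infinity. Consequently, at smooth points where $|\ell|\approx|x|$,
\begin{equation}\label{lift}
\text{there is }\xi\in T_xX\text{ with }\ell(\xi)=1\text{ and }|\xi|\lesssim1.
\end{equation}

We first apply the lemma to an auxiliary form $\ell_1$. We then choose $\ell$ nonzero at the special points of the root for $\ell_1$ and at the zeros of $\ell_1$ on $C$. Near the zeros of $\ell$ on $C$, the estimates of (c) are then supplied by $\ell_1$. Let $r$ be a positive smooth function on $\C^N\setminus\{0\}$ with $r(\lambda x)=|\lambda|r(x)$, equal to $|\ell|$ near the special lines of $Z$.

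\emph{The circles.} For $i\ge1$, a ball of $\mathcal T$ of rate $q_i$ has a canonical centre, the sum of the terms of exponent greater than $q_i$. Analytic continuation in $t$ permutes these centres. Let $S_i$ be the resulting covering of the circle of arguments of $t$. A point $\theta\in S_i$ and a value $r=|t|$ determine a centre $\gamma(\theta,r)\in\C^N$, and $|d\gamma/dt|\lesssim1$. By (a), distinct centres over the same $t$ are at distance $\gtrsim r^{q_{i-1}}$.

\emph{The blocks $A_i$.} Choose a linear form $w$ which vanishes on none of the lines in (b). Consider the points $x\in X_t$ for which $|x-\gamma|/r^{q_i}$ is large and $|x-\gamma|/r^{q_{i-1}}$ is small. By (b) and (c), they are smooth points, and both $x-\gamma$ and $T_xX_t$ are close in direction to the same line $L$ of the reduction.

Write $w(x-\gamma)=se^{\sqrt{-1}\psi}$, and let $\bT_i$ be the space of triples $(\theta,L,\psi)$. For large $H$ and $R$, the part of this region where $Hr^{q_i}\le s\le r^{q_{i-1}}/H$, $s>0$ and $r\ge R$ is a finite covering of $\bT_i\times\{(r,s)\}$. It therefore has the form $T_i\times\{(r,s)\}$. An affine change of $s$ removes the constant $H$. When $i=m+1$, the points with $s=0$ form the singular curves of $X$.

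\emph{The blocks $V_i$.} For $i\ge1$, use the coordinate $y=(x-\gamma)/r^{q_i}$. In this coordinate the curves $X_t$ converge to a bundle over $S_i$ of rotated copies of the reductions. Remove the ends of these curves along $|w|=H$, and neighbourhoods of their special points $p$ along $|w-w(p)|=1/H$. What remains is $\bM_i$. For $i=0$, use $y=x/r$ and remove neighbourhoods of the special circles from $Z\cap\{r=1\}$ in the same way. By (F1), the tangent lines and $\arg w$ define coverings of $\bT_i$ and $\bT_{i+1}$ by $\partial\bM_i$.

The centres of rate $q_{i+1}$ converge in the coordinate $y$ to the special points, smoothly in $(\theta,r^{-1/e})$ for some $e$. We correct $y$ by small translations, cut off away from the special points, so that these centres sit exactly at them.

Now fix a tubular retraction $\pi$ onto $\bM_i$ which preserves $\theta$ and $w$ near the boundary. For $i\ge1$ we require it to preserve $\theta$ everywhere. By (c), for large $r$ the map $(\pi,r)$ is a proper local diffeomorphism from the corresponding part of $X$ onto $\bM_i\times\{r\ge R\}$. This part is thus $M_i\times\{r\ge R\}$ for a finite covering $M_i\to\bM_i$. The product structures of adjacent blocks agree, since both lift that of $\bT_j\times\{r\ge R\}$.

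\emph{The metric.} On $V_i$ with $i\ge1$, the chain rule gives $|d\ell|+r^{q_i}|d\pi|\lesssim|dx|$. On $T_xX_t$ we have $r^{q_i}|d\pi|\approx|dx|$. With \eqref{lift}, this shows that the induced metric is comparable to the model metric. The same argument applies on $A_i$ to $|d\ell|+|d(w(x-\gamma))|$. On $V_0$ the tangent planes converge to those of $Z$, which gives the same conclusion.

In a ball of radius $c\rho(x)$, the surface is a union of graphs of small slope over a common plane. The distance between two such graphs can be measured in any uniformly transverse direction. By (c), it is comparable to one of finitely many monomials $r^\beta$ or $r^as^b$. For large $H$ and $R$, two different monomials have a large ratio throughout a block. So the monomial is locally constant in the pair, and it defines the exponent. This proves (P1). Property (P2) follows from the bounds on the centres.
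\end{proof}

We record three consequences of the construction.
\begin{itemize}
\item A pair in a fibre of $T_j\to\bT_j$, with $j\in\{i,i+1\}$, lies in a fibre of $M_i\to\bM_i$ exactly when $a+bq_i<q_i$. In that case $\beta=a+bq_i$.
\item For $i\ge1$, every component of a fibre of $M_i\to S_i$ meets $T_i$, since every component of an affine curve is unbounded.
\item $\bM_0$ is a circle bundle over a compact Riemann surface, possibly with boundary. On closed components its Euler number is nonzero.
\end{itemize}

\subsection*{The inner diagram}
Start with the outer diagram and put $\bM_i=M_i$ and $\bT_i=T_i$. At fixed $r$, the points of depth $\ge i$ form a bundle over $S_i$. Replace $S_i$ by the space of connected components of its fibres.

Next take $i=m+1,m,\dots,1$ in turn. Consider the components of $S_i$ over which this fibre is the cone on one circle (if $i=m+1$), or a disc of $M_i$ with its collar (if $i\le m$). Each of them gives a solid torus. We make this solid torus a part of $M_{i-1}$ and delete the corresponding components of $M_i$, $T_i$ and $S_i$. The result is the \textbf{inner diagram}.

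This operation changes lengths in the model by a bounded factor. To see this, write the solid torus as $S^1\times\{|\zeta|\le1\}$. Put $y=r^{q_i}\zeta$ on $V_i$, $y=s\zeta$ on $A_i$, and $y=r^{q_{i-1}}\zeta$ on the new part of $V_{i-1}$. The old and new metrics are both comparable to $dr^2+r^2d\theta^2+|dy|^2$ on $\{|y|\le r^{q_{i-1}}\}$.

The length metric of the new model satisfies (P1), with $F_x=\{x\}$. It satisfies (P2) because the fibres over $S_i$ are now connected and a path of length $\ll r^{q_{i-1}}$ from $x$ stays at depth $\ge i$. The new $M_0$ is Seifert fibred. Indeed, the circle fibres have nonzero $\theta$-degree on the boundary, whereas the meridians of the added solid tori have degree zero.

\begin{example}\label{ex}
Let $X=\Gamma\times\C$, where $\Gamma$ is a plane curve other than a union of parallel lines. One may take $Q=\{1,0\}$. Then $M_1$ is the product of a circle with $\Gamma$, the ends and singular points of $\Gamma$ being cut off. The exponents on $T_1$ and $T_2$ record the contacts between Puiseux roots at infinity and at the singular points. So data of the kind used in \cite{T} to classify curves globally appear here as a single layer.

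For $X=\{z=xy\}$ one may take $Q=\{1,1/2\}$. The link is $S^3$, the layer $M_0$ consists of two solid tori, and $M_1$ has annular fibres. No solid torus is absorbed. So $X$ is isomorphic to $\C^2$, but it differs from a plane at infinity even for the inner metric.
\end{example}

\section{Lipschitz geometry at infinity determines the diagram}\label{invariance}

We prove $(1)\Rightarrow(2)$ of Theorems \ref{outer} and \ref{inner} together. Let $\varphi$ be an outer or inner equivalence at infinity from $X$ to $X'$, and use the corresponding diagrams. Primes refer to $X'$. Every point is joined to a fixed compact set by a path of length $\lesssim r$, so $r'\circ\varphi\approx r$.

\begin{lemma}\label{scale}
We have $\rho'\circ\varphi\approx\rho$ near infinity.
\end{lemma}

\begin{proof}
By symmetry, it is enough to exclude a sequence of points $x$ with $\rho(x)>0$ and $\rho'(\varphi(x))\ll\rho(x)$. Call a component of $S'_j$ a leaf if it is not in the image of $S'_{j+1}$. The point $\varphi(x)$ is not in $V'_0$. Hence, within distance $\lesssim\rho'(\varphi(x))$ of it, there is a point $x'$ over a leaf of some $S'_j$ with
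$$\sigma:=\rho'(x')=r'(x')^{q_j}\lesssim\rho'(\varphi(x)).$$
Pass to a subsequence on which the leaf is fixed. By (P1) at $x$, a ball about $x'$ of radius $\approx\rho(x)\gg\sigma$ lies in a set uniformly bilipschitz to $D\times F_x$.

Suppose that $j=m+1$. In the outer case $x'$ is a singular point of $X'$. This contradicts Sampaio's theorem \cite{Sa} that a complex analytic germ bilipschitz to a Euclidean ball is smooth. In the inner case several branches meet at $x'$, so $X'$ is not even a topological manifold there.

Now suppose that $j\le m$. Rescale by $1/\sigma$ at $x'$ and pass to a limit. The limit is bilipschitz to $\R^4\times F$ for a finite metric space $F$. In the inner case it is also homeomorphic to the product of $\R^2$ with the interior of a connected bordered surface which is not a disc. Such a product is not simply connected, a contradiction.

In the outer case the limit is linearly isomorphic to $\C\times\Gamma$, where $\Gamma$ is the reduction of a minimal ball of the tree. This curve is smooth. Each of its components is simply connected, so it has one end. Its inner and outer distances are comparable, as they are in $\R^4$. On an end of degree at least two there are points with the same value of $w$ whose outer distance is $o(|w|)$ and whose inner distance is $\gtrsim|w|$. Therefore each component is a line. These lines are at finite Hausdorff distance, so they are parallel.

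By Lemma \ref{tree}(d), some pair in $T'_j$ over the leaf has $b\ne0$. Move this pair from $s\approx\sigma$ to a value with $\sigma\ll s\ll\rho(x)$. Its cost changes by an unbounded factor. But the pair stays on two fixed sheets of $D\times F_x$, so its cost stays comparable to their distance. This is a contradiction.
\end{proof}

We need the following classical results on orientable manifolds.
\begin{itemize}
\item[(T1)] Fix a diffeomorphism between the boundaries of two compact surfaces without closed components. The inclusion of the space of diffeomorphisms extending it into the space of homotopy equivalences extending it is a weak equivalence. This combines the Dehn--Nielsen--Baer theorem with \cite{Ep,ES}. The analogous statement for closed $1$-manifolds is elementary.
\item[(T2)] Consider compact irreducible $3$-manifolds which have nonempty boundary or are closed and Haken. A homotopy equivalence between them which is a diffeomorphism on the boundary is homotopic, relative to the boundary, to a diffeomorphism \cite{Wa}, \cite[Chapter 13]{He}.
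\item[(T3)] Closed Seifert fibred $3$-manifolds which are topologically $h$-cobordant are diffeomorphic \cite{Tu,KS}.
\end{itemize}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ of Theorems \ref{outer} and \ref{inner}]
We extract a homotopy equivalence from $\varphi$ and deform it to an isomorphism.

\emph{Step 1: the layers.} Fix numbers $\kappa_i\in(q_i,q_{i-1})$ and a very large $\Lambda$. The set
$$\{r=\Lambda,\ \Lambda^{\kappa_{i+1}}\le\rho\le\Lambda^{\kappa_i}\},$$
with no upper bound when $i=0$, is $M_i$ with collars attached. Identify it with $M_i$, respecting the boundary, the covering and the fibration. By Lemma \ref{scale}, $\varphi$ maps it into $A'_i\cup V'_i\cup A'_{i+1}$, away from $\{s=0\}$. Forgetting $r$ and $s$ gives a map $f\colon M_i\to M'_i$. It sends $T_j$ to $T'_j$, and the maps on adjacent layers agree on these tori.

These maps are homotopy equivalences. Indeed, relax the conditions on $r$ and $\rho$ by a constant factor. The enlarged sets all deformation retract to $M_i$. Each is sent by $\varphi$ into an enlargement on the other side, and the same holds for $\varphi^{-1}$. The same argument applies to each $T_i$.

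\emph{Step 2: the coverings.} We claim that $f$ takes each fibre of each covering to within $o(1)$ of a fibre of the corresponding covering, as $\Lambda\to\infty$. We also claim that the resulting map of fibres is a bijection preserving exponents.

By (P1), $\varphi$ matches the sheets which pass within a sufficiently small multiple of $\rho$ of a point. It preserves their mutual distances up to a bounded factor. Place a pair from a fibre of $T_i$ at $r=\Lambda$ and at a radius
$$H\Lambda^{q_i}\le s\le\Lambda^{q_{i-1}}/H,$$
where $H$ is a large constant and $s>0$. Its cost is a small multiple of $s$. The two image sheets therefore determine a pair in a fibre of $T'_i$ with comparable cost. This pair moves continuously with $s$, so its exponent does not depend on $s$.

There are finitely many exponents. Comparing costs at two different powers $s$ of $\Lambda$ thus shows that the two exponents are equal. When $\Lambda^{q_i}\ll s\ll\Lambda^{q_{i-1}}$, the sheets through a fibre of $T_i$ are exactly those at distance $\ll s$. This proves the claim for $T_i$.

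The pairs of a boundary torus which lie in a fibre of $M_i$ are recognized by their exponents. So the claim also holds on the parts of the collars of $M_i$ where $\rho/\Lambda^{q_i}$ tends to $0$ or to $\infty$. Where $\rho\approx\Lambda^{q_i}$, the sheets through a fibre of $M_i$ are exactly those at distance $\ll\rho$, and the claim follows directly from (P1). Every sequence has a subsequence of one of these kinds, so the claim is proved.

Define $\bar f\colon\bT_i\to\bT'_i$ by taking the centre of mass of the projected image of each fibre. Lifting the short geodesic homotopy changes $f$ slightly on $T_i$, so that it covers $\bar f$. The new map preserves exponents, and so it descends to $\partial\bM_i$ and $\partial\bM_{i-1}$.

Extend these small homotopies to the layers. Average in the same way over the fibres of $M_i\to\bM_i$, using a metric which is a product near the boundary. This does not change the boundary values. Now $f$ commutes with all the coverings and is bijective on their fibres. Each $\bar f$ is a homotopy equivalence, because its pullback $f$ along a surjective covering is one. From here on we deform the maps $\bar f$ and lift the homotopies, which preserves exponents.

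\emph{Step 3: the circles.} Let $\sigma_i$ denote the projections to $S_i$. Points of our copy of $M_i$ or $T_i$ with the same projection are at distance $\lesssim\Lambda^{\kappa_i}$. By (P2), their images have nearby projections to $S'_i$. Local sections of $T_i\to S_i$ and a partition of unity therefore give a map $h_i\colon S_i\to S'_i$ such that $h_i\sigma_i$ is close to $\sigma'_if$.

The map $h'_i$ obtained from $\varphi^{-1}$ satisfies $h'_ih_i\sigma_i\simeq\sigma_i$ on $T_i$. Since $\sigma_i$ is a surjective fibration with compact fibres, it follows that $h'_ih_i\simeq\mathrm{id}$. By symmetry, $h_i$ is a homotopy equivalence. Inductively, replace $h_{i+1}$ by the nearby map which covers $h_i$.

Take a nowhere zero vector field on $S'_1$. Lift it to each $S'_i$, then to each $\bT'_i$, and hence to $\partial\bM'_i$. Extend it to a lift on $\bM'_i$ for $i\ge1$. Moving $\bar f$ for a short time along these flows makes $\sigma'_i\bar f=h_i\sigma_i$ hold exactly.

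Next deform $h_1$ to a diffeomorphism, and follow this deformation by the same flows. On $\bM_0$, extend the boundary homotopies arbitrarily. Each $h_i$ is now both a local diffeomorphism and a homotopy equivalence, so it is a diffeomorphism.

\emph{Step 4: diffeomorphisms.} The maps $\bar f$ are homotopy equivalences on the fibres over $S_i$. By (T1), deform $\bT_i\to\bT'_i$ over $h_i$ to a diffeomorphism. Lift this homotopy to the boundaries of the adjacent manifolds $\bM_j$, and extend it over collars, fibrewise if $j\ge1$. All the boundary maps are now diffeomorphisms.

For $i\ge1$, (T1) deforms $\bM_i\to\bM'_i$ to a diffeomorphism, over $h_i$ and relative to the boundary. A component of $\bM_0$ with boundary is Seifert fibred and hence irreducible, so (T2) applies to it.

It remains to treat the closed components of $\bM_0$, which are independent of the rest of the diagram. In the inner case, two corresponding components are cross-sections of homeomorphic product ends. They are therefore $h$-cobordant, and (T3) applies.

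In the outer case they are circle bundles with nonzero Euler number. If the base has positive genus, (T2) applies. Otherwise both are the lens space $L(n,1)$ for the same $n$. The coverings with their exponents are then given by finite ultrametric spaces $F,F'$ and isometries $g,g'$ of order dividing $n$. Step 2 gives $(F,g)\cong(F',g'^k)$ for some $k$ prime to $n$.

The isometry group of $F'$ is built from the trivial group by direct products and by wreath products with symmetric groups. In such a group every element is conjugate to its powers of exponent prime to its order. Hence $(F,g)\cong(F',g')$, and the identity of $L(n,1)$ lifts to the required isomorphism.
\end{proof}

In the outer case, the isomorphism obtained is homotopic to the original map $f$ of links, unless $\bM_0$ has a lens space component. We use this in Section \ref{last}.

\section{The diagram determines Lipschitz geometry at infinity}\label{converse}

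On the model of the outer diagram, let $\delta(x,y)$ be the infimum of the total length and cost of finite chains of paths and jumps from $x$ to $y$. The next lemma plays the role of the reduction to points in one fibre of a projection which is used for curves in \cite{NP,T}.

\begin{lemma}\label{chain}
Near infinity, $\delta(x,y)\approx|x-y|$.
\end{lemma}

\begin{proof}
Proposition \ref{blocks} gives $|x-y|\lesssim\delta(x,y)$. For the converse, note that in the model one can change $r$ along a path of length $\lesssim$ the change. Outside $V_0$ the same holds for $\ell$, by the lifted vector fields of Step 3 above. A small relative change of $\ell$ alters $\rho$ by a bounded factor.

First suppose that $|x-y|$ is at most a small multiple of $\rho(x)$ or of $\rho(y)$, say of $\rho(x)$. By (P1), we can move $y$ along its sheet to a point of $F_x$ and then make a sheet jump to $x$. The length and the cost are both $\lesssim|x-y|$.

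Next suppose that $|x-y|\ge c'r(x)$ for a small fixed $c'>0$. Move $y$ to the level $r(x)$ and make a ball jump with $i=0$.

In the remaining case $\rho(x),\rho(y)\lesssim|x-y|\le c'r(x)$, so both points are outside $V_0$. Move $y$ by a path of length $\lesssim|x-y|$ to a point $y_1$ with $\ell(y_1)=\ell(x)$. Let $i$ be the largest index such that $x$ and $y_1$ have depth $\ge i$ and the same image in $S_i$. The ball jump between them costs $\max\{r^{q_i},\rho(x),\rho(y_1)\}$, so it is enough to show that $r^{q_i}\lesssim|x-y|$.

If one of the two points lies in $A_i\cup V_i$, then its scale is at least $r^{q_i}$, and we are done. Otherwise they lie near different special points of the same reduction. Then $r^{q_i}\lesssim|x-y_1|\lesssim|x-y|$.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ of Theorems \ref{outer} and \ref{inner}]
An isomorphism of diagrams, multiplied by the identity in $r$ and $s$, gives a homeomorphism $\Phi$ of the models. It multiplies $d\theta$ by a factor bounded away from $0$ and $\infty$, and it changes each metric $g$ by a bounded factor. So it changes lengths by a bounded factor. This proves Theorem \ref{inner}. For outer diagrams, $\Phi$ also preserves jumps and their costs. Theorem \ref{outer} now follows from Lemma \ref{chain}.
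\end{proof}

\section{Lipschitz geometry of smooth complex algebraic surfaces}\label{last}

Let $X$ and $X'$ be smooth and connected. Their cores are $W=X\cap\{r\le R\}$ and $W'=X'\cap\{r'\le R\}$. The boundaries are connected, because a connected Stein surface has one end.

\begin{proof}[Proof of Theorem \ref{global}]
Assume (1), and glue the map of cores to the map $\Phi$ of Section \ref{converse}. The result is locally bilipschitz everywhere, is bilipschitz near infinity, and preserves $r$ there. By compactness it is bilipschitz, which is (2). Clearly (2) implies (3).

Assume (4). The same gluing gives a homeomorphism $h\colon X\to X'$ equal to $\Phi$ outside $W$. We use Sullivan's theorem in its relative form \cite{Su,TV}. In dimensions other than four, a homeomorphism of Lipschitz manifolds which is locally bilipschitz near a closed set can be approximated by locally bilipschitz homeomorphisms which agree with it on that set.

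Apply this to $h\times\mathrm{id}$ on the $6$-manifold $X\times(\C/\Z^2)$, changing it only over a compact neighbourhood of $W$. Lift the result to $X\times\C$. The lift is at bounded distance from $h\times\mathrm{id}$ and equals $\Phi\times\mathrm{id}$ away from a compact part of $X$. By periodicity, it is uniformly locally bilipschitz over every compact part of $X$. Hence it is bilipschitz, which is (3).

Finally, assume (3) and the additional hypotheses. Let $\varphi\colon X\times\C\to X'\times\C$ be bilipschitz. Every limit of its rescalings at infinity is a bilipschitz homeomorphism $\psi\colon Z\times\C\to Z'\times\C$. We claim that $\psi(\{0\}\times\C)=\{0\}\times\C$.

At a point outside $\{0\}\times\C$, the tangent cone of $Z'\times\C$ is the product of $\C^2$ with a union of lines through $0$. Suppose that a point of $\{0\}\times\C$ were mapped to such a point. Bilipschitz germs have bilipschitz tangent cones \cite{Sa}, so $Z\times\C$ would be bilipschitz to that product. By the regularity theorem of \cite{Sa}, this equivalence matches irreducible components and forces those of $Z$ to be planes. Any two of these planes would meet along the same line. Then $C$ would be a union of concurrent lines, which is excluded. So $\psi$ maps $\{0\}\times\C$ into itself. Being proper and injective, it maps it onto itself, and the claim holds.

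It follows that $r'\circ\varphi\approx r$ near infinity on every region $\{(x,v):|v|\le Hr(x)\}$, and likewise for $\varphi^{-1}$. On these regions the proof of Lemma \ref{scale} applies, with each sheet and each limit space multiplied by $\C$.

Steps 1--4 of Section \ref{invariance} then apply to the map $\varphi_0=\mathrm{pr}_{X'}\circ\varphi(\cdot,0)$. The only change is in Step 1, where the enlarged sets are multiplied by discs of radius $\approx\Lambda$. The link is connected and $C$ is not a smooth rational curve, so $\bM_0$ has no lens space component. We obtain an isomorphism of outer diagrams whose boundary homeomorphism $k\colon\partial W\to\partial W'$ is homotopic to the map induced by $\varphi_0$ at infinity.

The map $\varphi_0$ is proper and is a homotopy equivalence. Hence $k$ extends to a homotopy equivalence $(W,\partial W)\to(W',\partial W')$. Orient $W'$ so that this equivalence has degree one.

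We now use Boyer's theorem \cite[(0.7), (0.8)]{Bo}. An orientation preserving homeomorphism $k$ between the connected boundaries of compact simply connected smooth $4$-manifolds extends to a homeomorphism under two conditions. There must be an isometry of intersection forms compatible with $k$ in the homology sequences of the pairs. If the forms are even, $W\cup_k(-W')$ must also be spin.

Our homotopy equivalence supplies the isometry. It also shows that $W\cup_k(-W')$ is homotopy equivalent to the double of $W$, which is spin when the form is even. Therefore $k$ extends to a homeomorphism, which is (4).
\end{proof}

\end{document}
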